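# Universality of the Cusp-Airy Process

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. The tiling model: level lines and loops
3. Non-intersecting geometric walks
4. Barriers and the frozen wedge
5. Improvement of flatness
6. The choice of a deterministic frame
7. Convergence to the cusp-Airy process

**Abstract.** A split cusp is a cusp of the arctic curve of a lozenge tiling into which two different frozen phases descend. Near it, the lozenges of the third type form two interlacing arrays, coupled along a common line. The cusp-Airy process was found at such points in exactly solvable domains and was conjectured to be universal. We prove that, up to one asymmetry parameter, it is the only possible local limit in an arbitrary domain. Along subsequences, either the lozenges converge to a cusp-Airy process, or the first lozenges on two adjacent lines separate on that scale. If the domain is symmetric about the axis of the cusp, the full sequence converges to the process of Duse, Johansson and Metcalfe. The domain need not be a polygon or simply connected, and no rate of convergence to the limit shape is assumed.

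## 1 Introduction

Where the arctic curve of a random tiling touches the boundary, the tiles of one type interlace and converge to the spectra of the minors of a GUE matrix [JN, OR]. Aggarwal and Gorin [AG] proved this for general simply connected domains.

Non-convex domains produce two interlacing arrays that grow in opposite directions. When these share finitely many particles, the limit is the coupled GUE-minor process of Adler and van Moerbeke [AvM1], or more generally the discrete tacnode process [AJvM]. When the number of shared particles is proportional to the size of the domain, the common line has an edge. The arctic curve can have a *split cusp* there, also called a cuspidal turning point [OR]. Duse, Johansson and Metcalfe [DJM] found the *cusp-Airy process* at such points. They gave a full proof for a class of half-hexagons with a prescribed top row, and a conditional one for a notched hexagon.

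This is one of six processes conjectured in [ADPZ] to describe all boundary points of the liquid region; see the survey [AvM2]. For polygons, the Airy and Pearcey cases were proved in [AH] and [HYZ], under genericity assumptions that exclude split cusps. Huang [H2] has recently approximated the inverse Kasteleyn matrix throughout a simply connected polygon and deduced Gaussian free field fluctuations. We treat the split cusp in general domains, by a method that uses no formula for the domain. We first describe the two objects to be compared.

**I. Tilings with a split cusp.** Give the triangular lattice coordinates $(t,y)\in\mathbb Z^2$, with edges $\pm(1,0),\pm(0,1),\pm(1,-1)$. The *columns* $y=\text{const}$ are vertical and $t$ increases downwards. A lozenge tiling is locally encoded by an integer *height function*, for which
$$H(t+1,y)-H(t,y),\quad H(t,y-1)-H(t,y),\quad H(t+1,y-1)-H(t,y)\ \in\{0,1\}.$$
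Put a *dot* at $(t,y)$ when $H(t+1,y)>H(t,y)$. The dots mark the lozenges that the columns cut in two. The *frozen pattern* $H^0(t,y)=-\max(y,0)$ has no dots, and consists of two phases meeting along column $0$.

For real $\gamma,s$ and $\zeta$ in the upper half-plane $\mathbb H$, the equation
$$\omega^3+\gamma\omega^2+s\omega+\zeta=0$$
has exactly one root $\omega=\omega_s(\zeta)$ in $\mathbb H$. It extends continuously to real $\zeta=\xi$. There it is either non-real, and $(s,\xi)$ is called *liquid*, or it is the middle real root. With $\operatorname{Im}\log(-\omega)\in[-\pi,0]$, set
$$\Phi_s(\zeta)=\frac{\omega^3}3+\frac{\gamma\omega^2}2+s\omega+\zeta\log(-\omega),\qquad \mathsf H_\gamma(s,\xi)=\frac1\pi\operatorname{Im}\Phi_s(\xi).$$
The profile $\mathsf H_0$ is the model split cusp. It equals $H^0$ on the wedge $s\le0$, $27\xi^2\le4|s|^3$.

Let $\mathcal D_N$ be finite tileable regions, possibly with holes and slits, tiled uniformly at random. We say that they have a *split cusp* if the following holds for some rectangle $\Pi=[-t_1,t_2]\times[-y_1,y_1]$ around the origin and some $t_3,\delta_0,\kappa>0$.

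* **(A)** The part of $N\Pi$ not interior to $\mathcal D_N$ contains the top side of $N\Pi$ and lies in $\{t\le-t_3N\}$. Every tiling, continued by the frozen pattern, has a height function $H$ on $N\Pi$ that equals $H^0$ on this part.
* **(B)** $N^{-1}H(N\,\cdot)$ converges in probability, uniformly on $\Pi$, to a function $\mathfrak h$. This function equals $H^0$ where $t\le0$ and $|y|\le\delta_0|t|^{3/2}$. Moreover, locally uniformly,
$$\lim_{\varrho\to0}\ (\kappa\varrho^3)^{-1}\,\mathfrak h(\kappa\varrho^2s,\kappa\varrho^3\xi)=\mathsf H_0(s,\xi).$$

Condition (A) says that the frozen wedge issues from the boundary, for instance from a notch or a slit. Condition (B) concerns only the limit shape [CKP]. Its last part follows by rescaling whenever the complex Burgers equation [KO] is solved near the cusp by $y+tw+Z(w)=0$, with $Z(w)=\kappa w^3+O(w^4)$ analytic.

Write $h=H-H^0$. Then $h(t,y)$ counts the dots of column $y$ above $t$, and it is nondecreasing in $t$ and in $|y|$. Let $\tau_y$ be the position of the first dot in column $y$.

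**II. The cusp-Airy process.** For $\beta\in\mathbb R$ put $\Psi_s(u)=u^3/3+\beta u^2/2+su$. The process lives on $\mathbb R\times\mathbb Z$ and is determinantal with kernel
$$
\begin{aligned}
\mathbb K_\beta(s,y;s',y')=&-\mathbb 1_{s'\ge s,\ y'>y}\frac{(s'-s)^{y'-y-1}}{(y'-y-1)!}\\
&-\frac1{(2\pi i)^2}\int_{\Gamma_R+\mathcal C_2}\!du\int_{\Gamma_L+\mathcal C_1}\!dv\ \frac{(-u)^y}{(-v)^{y'}}\,\frac{e^{\Psi_s(u)-\Psi_{s'}(v)}}{u-v}.
\end{aligned}\tag{1}
$$
Here $\mathcal C_j$ is the counterclockwise circle of radius $j$ about $0$. The contour $\Gamma_R$ consists of the rays $3+e^{\pm i\pi/4}\mathbb R_+$, oriented downwards, and $\Gamma_L$ of the rays $-3+e^{\pm3i\pi/4}\mathbb R_+$, oriented upwards. For $\beta=0$ this is the kernel of [DJM], after changing $s$ to $-s$, conjugating by $(-1)^y$ and exchanging the two circles.

We now state three theorems. In each of them, $\mathcal D_N$ has a split cusp.

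**Theorem 1.1.** *Every subsequence has a further subsequence along which one of the following holds.*

*(i) There are $\beta\in\mathbb R$ and integers $t_N=o(N)$ such that the dots, in the coordinates $\big((t-t_N)/(\kappa N)^{1/3},\,y\big)$, converge to the process with kernel $\mathbb K_\beta$. The counts $h$ converge jointly as well. In particular, $\beta^2/4-(\tau_0-t_N)/(\kappa N)^{1/3}$ converges to the GUE Tracy–Widom law.*

*(ii) For one choice of sign, $N^{-1/3}(\tau_0-\tau_{\pm1})\to\infty$ in probability.*

**Theorem 1.2.** *If the regions $\mathcal D_N$ are symmetric under reflection in column $0$, then (i) holds along the full sequence, with $\beta=0$.*

The third theorem shows how the alternative and the value of $\beta$ are read off from the height function.

**Theorem 1.3.** *For every small $\gamma_0>0$ there are deterministic sequences $t_N=o(N)$, $T$, $K\to\infty$, $\gamma\in[-\gamma_0,\gamma_0]$ and $\varepsilon$, with*
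$$T^3/K^2\sim\kappa N,\qquad \varepsilon=o(\gamma^2+K^{-2/3}),$$
*such that, with probability tending to $1$,*
$$|H(t_N+sT,\xi K)-K\mathsf H_\gamma(s,\xi)|\le\varepsilon K\quad\text{for }|s|,|\xi|\le1 .$$
*If $\gamma K^{1/3}\to\beta$, then (i) holds with this $\beta$. If $\gamma K^{1/3}\to\pm\infty$, then (ii) holds with that sign.*

*Remark.* The parameter $\beta$ corresponds to a term of order $N^{2/3}$ in the height, which (B) does not see. For the exact dilations of a non-symmetric polygon with a split cusp one expects (i) with $\beta=0$; we do not prove this. A different kernel was reported in [AvM3] for an iterated limit of the discrete tacnode kernel. That limit is not covered here, but by Theorem 1.1 no second process occurs at a split cusp.

Section 2 contains two facts about height functions, based on cluster swapping [Sh] and on double-dimer loops, which were also used in [AG]. Section 3 proves rigidity for geometric walks from arbitrary initial data; compare [H1]. Section 4 uses these walks as barriers, in the spirit of [AH, HYZ]. Section 5 carries the macroscopic information (B) down to small scales, following the improvement of flatness scheme of elliptic regularity theory [Sa]. Section 6 removes the randomness from the resulting parameters, and Section 7 computes the limit.

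## 2 The tiling model: level lines and loops

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. The positive constants $C,c$ may change from line to line. We use the standard *monotonicity* [CEP]: uniform height functions with ordered boundary values can be coupled so that they are ordered everywhere.

**Lemma 2.1.** *Let $H,H'$ be independent random height functions on a rectangle $B$, each uniform given its boundary values, with $|B|,|H|,|H'|\le N^C$. Suppose that $|H'-\varphi|\le E$ on $B$ w.o.p., where $\varphi$ is deterministic and $E\ge1$. Then w.o.p. every vertex $z$ is joined to $\partial B$ by a lattice path on which $H-\varphi\ge(H-\varphi)(z)-5E$, and by one on which $H-\varphi\le(H-\varphi)(z)+5E$.*

*Proof.* Let $m=\lfloor2E\rfloor+1$. Fix $z$ and $k$, and consider the event that $|H'-\varphi|\le E$ and $(H-H')(z)=k+m$. Let $U$ be the component of $\{H-H'>k\}$ containing $z$. If $U$ meets $\partial B$, it contains a path of the first kind.

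Otherwise $H-H'=k$ on the outer boundary of $U$, since $H-H'$ changes by at most $1$ along an edge. Replace $(H,H')$ by $(H'+k,H-k)$ on $U$. This gives two height functions with the same boundary values. The map is injective, because $U$ is the component of $z$ in $\{H-H'<k\}$ for the new pair. It therefore preserves probability. The new $H'$ exceeds $\varphi+E$ at $z$, so this case has negligible probability.

Sum over $z$ and $k$. The second path is obtained symmetrically. ∎

**Lemma 2.2.** *Let $H,\widetilde H$ come from two independent tilings of $\mathcal D_N$, and fix $n_0$. The following hold w.o.p.*

*(a) $|H-\widetilde H|\le(h+\widetilde h)^{1/2}\log N$ on $N\Pi$.*

*(b) Take any path in $N\Pi$ that starts at a vertex $z_0$ with $h=\widetilde h=0$, follows a column, then follows a row, and ends at $z$. Suppose that along it $H-\widetilde H$ is within $A\ge1$ of a function with at most $n_0$ intervals of monotonicity. Then $|H-\widetilde H|(z)\le A\log^3N$.*

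*Proof.* The two tilings, viewed as dimer covers, superpose to doubled edges and disjoint loops. Given this picture, the loops have independent uniform orientations. Hence $(H-\widetilde H)(z)$ is a sum of $L$ independent signs, one for each loop separating $z$ from the top of $N\Pi$. Each such loop crosses the column above $z$ at a dot of one of the tilings. So $L\le h(z)+\widetilde h(z)$, and Hoeffding's inequality gives (a).

In (b), these $L$ loops are the ones separating $z$ from $z_0$, and they are nested. Just after the path crosses the $j$th of them for the last time, $H-\widetilde H$ equals the sum of the first $j$ signs. We may assume that $A$ is an integer.

Suppose $L>A^2\log^3N$, and cut the signs into blocks of length $100A^2$. Disjoint pairs of consecutive blocks independently have probability at least $c$ of rising by more than $2A$ and then falling by more than $2A$. So w.o.p. more than $n_0$ pairs do so, which the hypothesis forbids. If $L\le A^2\log^3N$, Hoeffding's inequality gives the bound. There are polynomially many choices of the path and of $A$. ∎

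## 3 Non-intersecting geometric walks

### 3.1 Basic notations

Let $0<q\le\frac12$ and $\mathcal T(x,x')=(1-q)q^{x'-x}\mathbb 1_{x'\ge x}$. As an operator on polynomials, $\mathcal T$ preserves leading terms, and
$$\mathcal T^{-1}p(x)=\frac{p(x)-qp(x+1)}{1-q}.$$
So the Vandermonde determinant $\Delta$ is invariant when $\mathcal T$ acts on each variable.

Start $n\ge3$ walkers at integers $a_1>\dots>a_n$, with transition probabilities $\frac{\Delta(x')}{\Delta(x)}\det[\mathcal T(x_i,x_j')]$. A step is allowed exactly when $x_i\le x_i'<x_{i-1}$ for all $i$, and the probability of a trajectory depends only on its endpoints. Hence
$$W(t,y)=\#\{i:x_i(t)\ge y\}$$
is a height function, uniform on any rectangle given its boundary values. If $X_1,\dots,X_n$ are independent with law $\mathcal T^t(0,\cdot)$, then for symmetric $F$,
$$\mathbb E\,F(x(t))=\mathbb E\,[(\Delta F)(a+X)]/\Delta(a).\tag{2}$$
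Put $D_t(z)=\prod_i(z-x_i(t))$, and let $(x)_t=\Gamma(x+t)/\Gamma(x)$.

For a nonzero compactly supported density $0\le\mu\le1$, define on $\mathbb H$
$$\Lambda_0(u)=\int\log(u-x)\mu(x)dx,\qquad G=\Lambda_0',\qquad V=\frac{qe^G}{1-qe^G},\qquad z_t(u)=u+tV(u).$$
Since $-\pi<\operatorname{Im}G<0$, the function $V$ is a real constant plus the Cauchy transform of a finite positive measure. By [Bi], $z_t$ maps $\{u\in\mathbb H:\operatorname{Im}z_t(u)>0\}$ conformally onto $\mathbb H$ and extends to a homeomorphism of the closures. Any $u\in\mathbb H$ with $z_t(u)$ real lies on the boundary of this region. Let $u_t$ be the inverse map and set
$$\Lambda_t(z)=\Lambda_0(u)+tV(u)G(u)-t\log(1+V(u))-t\log(1-q),\qquad u=u_t(z).\tag{3}$$
Then $\Lambda_t'=G\circ u_t$, and $\Lambda_t$ is the logarithmic potential of a density $0\le\mu_t\le1$ with the same mass as $\mu$.

On the half-plane $\operatorname{Im}u>\operatorname{Im}z$, consider
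$$S(u)=\Lambda_0(u)+(u-z)\log q-\int_0^t\log(z-u+x)\,dx+t\log\frac{t}{e(1-q)}.$$
The equation $S'(u)=0$ is equivalent to $z_t(u)=z$. So $u_t(z)$ is the only critical point, it is simple, and the critical value is $\Lambda_t(z)$. In particular, if $\mu$ depends linearly on a parameter $\lambda$, then
$$\partial_\lambda\Lambda_t(z)=(\partial_\lambda\Lambda_0)(u_t(z)).\tag{4}$$

### 3.2 Rigidity

**Proposition 3.1.** *Suppose that $n$, $|a_i|$, $t$, $1/q$ and the support of $\mu$ are bounded by $N^C$, and that $|W(0,y)-\int_y^\infty\mu|\le3$ for all $y$. Then w.o.p.*
$$|W(t,y)-\pi^{-1}\operatorname{Im}\Lambda_t(y)|\le\log^4N\quad\text{for all }y.$$

*Proof.* Assume $t\ge1$. The support of $\mu_t$ is polynomially bounded. By (2), so are the positions of the walkers, w.o.p.

*Step 1: two moment formulas*, of the type studied in [BS]. For $k=0,1$ let
$$P_k=\mathcal T^{-t}(x^kD_0),\qquad Q_k(x)=\sum_i\frac{a_i^k\,\mathcal T^t(a_i,x)}{D_0'(a_i)},\qquad \widehat Q_k(z)=\sum_x\frac{Q_k(x)}{z-x}=\mathbb E\frac{(z-X_1)^k}{D_0(z-X_1)}.$$
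Write $D(z)=\prod(z-x_i)$. Up to sign, $(z-z')\Delta(x)D(z)D(z')$ is a Vandermonde determinant in $n+2$ variables. Applying $\mathcal T^t$ to the $x_i$ is thus the same as applying $\mathcal T^{-t}$ to $z$ and $z'$.

Similarly, $(z-z')\Delta(x)/(D(z)D(z'))$ is, up to sign, the determinant with columns $(z-x_i)^{-1},(z'-x_i)^{-1},x_i^{n-3},\dots,1$. Applying $\mathcal T^t$ to the $x_i$ amounts to replacing $z,z'$ by $z-X_1,z'-X_2$ and averaging. Taking $z'=\bar z$ in (2) gives, for $\operatorname{Im}z=1$,
$$\mathbb E|D_t(z)|^2\le|P_0(z)P_1(z)|,\qquad \mathbb E|D_t(z)|^{-2}\le|\widehat Q_0(z)\widehat Q_1(z)|.\tag{5}$$

*Step 2: for polynomially bounded integers $x$,*
$$|P_k(x)|\le N^Ce^{\operatorname{Re}\Lambda_t(x+i)},\qquad |Q_k(x)|\le N^Ce^{-\operatorname{Re}\Lambda_t(x+i)}.\tag{6}$$
By the residue theorem,
$$P_k(x)=\frac{-t!}{(1-q)^t}\oint\frac{u^kq^{u-x}D_0(u)}{(x-u)_{t+1}}\frac{du}{2\pi i},\qquad Q_k(x)=\frac{(1-q)^t}{(t-1)!}\oint\frac{u^kq^{x-u}(x-u+1)_{t-1}}{D_0(u)}\frac{du}{2\pi i}.\tag{7}$$
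The first contour surrounds $[x,x+t]$. The second crosses the real axis in $(x,x+t)$ and surrounds everything to the left. Take $z=x+i$ in $S$. For $\operatorname{Im}u\ge1$, the two integrands, with their prefactors, have modulus $\exp(\pm\operatorname{Re}S(u)+O(\log(N+|u|)))$.

Four arcs of constant $\operatorname{Im}S$ leave $u_t(z)$. Along them $\operatorname{Re}S$ is alternately increasing and decreasing. On the line $\operatorname{Im}u=1$, the quantity $\operatorname{Im}S'$ is positive on the segment $(z,z+t)$ and negative outside it. At infinity, $S'\to\log q<0$. It follows that an ascending arc ends on the segment or tends to $-\infty$. A descending arc ends on one of the two complementary half-lines or tends to $+\infty$.

Two arcs cannot share a destination. Indeed, $\operatorname{Im}S$ is strictly monotone along the segment and along each half-line, and in the vertical direction near infinity; and two arcs with the same endpoint would enclose a region on which $\operatorname{Im}S$ is constant. So the two ascending arcs join the segment to $-\infty$. The descending arcs lie on opposite sides of this curve. They therefore join the left half-line to the right half-line or to $+\infty$.

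Inside a disc of polynomial radius, replace these two curves by nearby simple paths on the grid $(\mathbb Z+\frac12)+i\mathbb Z$. These paths have polynomial length, and $\operatorname{Re}S$ changes by $O(\log N)$. Outside the disc the curves are nearly horizontal and the integrands decay exponentially. Drop the finite endpoints vertically to the real axis, which costs a factor $N^C$, and add the mirror images. The resulting contours are admissible in (7) and give (6).

*Step 3.* Choose a monic polynomial $\widetilde D$ of degree $n$ with simple integer zeros, whose counting function is within $O(1)$ of that of $\mu_t$. Then $\log|\widetilde D(x+i)|=\operatorname{Re}\Lambda_t(x+i)+O(\log N)$. Also $|\widetilde D(x)|\le|\widetilde D(x+i)|$, and $|\widetilde D'(x)|\ge c|\widetilde D(x+i)|$ at the zeros. We have
$$\frac{P_k(z)}{\widetilde D(z)}=p_k(z)+\sum_{\widetilde D(x)=0}\frac{P_k(x)}{\widetilde D'(x)(z-x)},\qquad \widetilde D(z)\widehat Q_k(z)=\widehat p_k(z)+\sum_x\frac{\widetilde D(x)Q_k(x)}{z-x}.$$
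Here $p_k,\widehat p_k$ are monic of degree $k$ with polynomially bounded coefficients. In the last sum, the terms beyond a polynomial range are negligible because of the factor $q^x$ in $Q_k$. So (5) and (6) give $\mathbb E|D_t/\widetilde D|^{\pm2}\le N^C$ at the points $x+i$.

Let $f=\log(D_t/\widetilde D)$. By Markov's inequality, w.o.p. $|\operatorname{Re}f(x+i)|\le\log^2N$ for all integers $x$ in a polynomial range. On the line $\operatorname{Im}z=1$ we have $|f'|\le C\log N$, and far away $|f|\le N^C/|z|$. Hence $|\operatorname{Re}f|\le C\log^2N$ on $\operatorname{Im}z\ge1$, and so $|f'(z)|\le C\log^2N/(\operatorname{Im}z-1)$.

Integrating down from infinity gives $|\operatorname{Im}f(y+2i)|\le C\log^3N$. Finally, $\pi^{-1}\operatorname{Im}f(y+2i)$ is the difference of the two counting functions at $y$, up to $O(\log N)$. ∎

### 3.3 The kernel of the dots

Put $R_{t,y}(u)=q^uD_0(u)/(y-u)_t$. The following formulas are of the same kind as those in [P, GP].

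**Lemma 3.2.** *The dots of $W$ are determinantal with kernel*
$$-\mathbb 1_{t'\ge t,\ y'>y}\binom{t'-t+y'-y-1}{y'-y-1}-\frac{t!}{t'!}\frac1{(2\pi i)^2}\oint\!\!\oint\frac{R_{t,y}(u)}{R_{t',y'}(v)}\frac{du\,dv}{(y+t-u)(u-v)}.\tag{8}$$
*The $u$-contour surrounds $y,\dots,y+t$, and the $v$-contour consists of small circles about the $a_i<y'$. Moreover, with non-nested contours,*
$$\mathbb E[W(t,y)-W(0,y)]=-\frac1{(2\pi i)^2}\oint\!\!\oint\frac{R_{t,y}(u)}{R_{t,y}(v)}\frac{du\,dv}{(u-v)^2}.\tag{9}$$

*Proof.* The walkers are disjoint paths in the network with edges $(t,x)\to[t,x]$, $[t,x-1]\to[t,x]$ and $[t,x]\to(t+1,x)$, of weights $1$, $q$ and $1-q$. Their endpoints are weighted by $\Delta$. A dot at $(t,y)$ is the edge $[t,y-1]\to[t,y]$.

Let $\ell_i$ be the Lagrange polynomials of the points $a_i$. By the Lindström–Gessel–Viennot and Eynard–Mehta theorems [BR], these edges are determinantal with kernel
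$$\frac q{1-q}\Big(\sum_i(\mathcal T^{-t}\ell_i)(y)\,\mathcal T^{t'+1}(a_i,y'-1)-\mathbb 1_{t'\ge t}\,\mathcal T^{t'+1-t}(y,y'-1)\Big).$$
Write the two factors in the sum as in (7), and conjugate by $(1-q)^tq^y$. This gives (8). To obtain (9), sum the diagonal of (8) over time, using
$$(u-v)\frac{(y-v)_j}{(y-u)_{j+1}}=\frac{(y-v)_{j+1}}{(y-u)_{j+1}}-\frac{(y-v)_j}{(y-u)_j}.$$
The boundary term $j=0$ has no pole inside the $u$-contour. ∎

**Lemma 3.3.** *Let $R(u)=q^u\prod_a(u-a)/\prod_j(j-u)$, with all $a<u_0<j$. Put $x_a=|u-u_0|/(u_0-a)$. Then*
$$\pm\log\Big|\frac{R(u)}{R(u_0)}\Big|\le\pm\frac{R'}{R}(u_0)\operatorname{Re}(u-u_0)-c\sum_a\min(x_a,x_a^3).$$
*The upper sign applies on the rays from $u_0$ at angles $\pm\pi/4$, and the lower sign on the rays at angles $\pm3\pi/4$.*

*Proof.* The squared modulus of each normalized linear factor has the form $1\pm x+x^2/2$ with $x\ge0$. Both $x-\log(1+x+x^2/2)$ and $x+\log(1-x+x^2/2)$ are at least $c\min(x,x^3)$. ∎

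Suppose now that the zeros of $R_{t,y}$ lie to the left of an interval $[v_0,u_0]$ of length $\ell$, that its poles lie to the right, and that $R_{t,y}'/R_{t,y}\le-\alpha<0$ on the interval. Open the contours of (9) into such rays from $v_0$ and $u_0$. Lemma 3.3 gives
$$\mathbb E[W(t,y)-W(0,y)]\le C(\alpha\ell)^{-2}e^{-\alpha\ell}.\tag{10}$$

## 4 Barriers and the frozen wedge

Fix $0<\delta\le1/100$, and let $\gamma_0$ be small in terms of $\delta$. A *frame* consists of integers $T,M\ge1$, $J$, $t_0$, all at most $N^2$ in absolute value, and a number $\varepsilon$ with $1/\varepsilon\in\mathbb N$. We put
$$\varrho=(T/M)^{1/2},\qquad K=T\varrho,\qquad\gamma=\frac J{M\varrho},\qquad t=t_0+sT,\qquad y=\xi K,$$
and require
$$|\gamma|\le\gamma_0,\qquad\varrho^{3/5}\le\varepsilon,\qquad\varepsilon K\ge N^{1/100}.$$
There are polynomially many frames. The *box* of a frame is $|s|,|\xi|\le1$. In this section and the next, $o(1)$ is uniform as $\varepsilon+1/N\to0$.

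With $w=\varrho\omega$, the profile of the frame is
$$K\mathsf H_\gamma=\pi^{-1}\operatorname{Im}\big[Mw^3/3+Jw^2/2+(t-t_0)w+y\log(-w)\big].\tag{11}$$
It does not depend on $T$. Since $w$ is a critical point of the bracket, the first derivatives of (11) are computed with $w$ held fixed.

The top side of the box is frozen for $|\xi|\le0.3$ and liquid for $|\xi|\ge0.5$. The other three sides are liquid. Write $\zeta_s(\omega)=-(\omega^3+\gamma\omega^2+s\omega)$, and attach to a point $(s,\xi)$ the number
$$\hat u(s,\xi)=\zeta_{-1}(\omega)=\xi+(s+1)\omega,\qquad\omega=\omega_s(\xi).$$

We perturb the top side by $\varepsilon Kf(\xi)$, where $f$ is one of the following. The constant $C_*\ge1$ will be chosen later.

* $f^+=C_*\psi$. Here $\psi$ is smooth and even, vanishes on $[0,\delta/2]$, increases on $[\delta/2,\delta]$, and equals $1$ on $[\delta,\infty)$.
* $f^-=-\min\big(C_*,\ \varepsilon^{-1}(\mathsf H_\gamma(-1,\xi)+\max(\xi,0))\big)$.
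* A fixed $f\in C_c^\infty(0.6,0.8)$.

For small $\varepsilon$, the function $\mathsf H_\gamma(-1,\cdot)+\varepsilon f$ has slope in $[-1,0]$. Let $\mu(y)$ be minus this slope at $\xi=y/K$ for $|\xi|\le\varrho^{-2/3}$, and zero elsewhere.

First take $f=0$, and write $\hat u=u/K$ and $\omega_0=\omega_{-1}(\hat u)$. The function $\log(-\omega_0)$ has bounded imaginary part, whose boundary value is $-\pi$ times the untruncated density. By its Herglotz representation, for bounded $\hat u$,
$$G(u)=\log(-\omega_0)+b+O(\varrho^{2/3}),\qquad b\in\mathbb R,\quad|b|\le\tfrac23\log(1/\varrho)+C.$$
Set $q=\varrho e^{-b}$, which is small and at least $N^{-C}$. We keep this $q$ for all $f$.

The perturbation changes $G$ by $O(\varepsilon)$ at any fixed distance from the support of $f'$. Let $\bar t=(s+1)T$ be the time counted from the top side. At bounded such points,
$$V(u)=-\varrho\omega_0(1+O(\varepsilon)),\qquad z_{\bar t}(u)/K=\zeta_s(\omega_0)+O(\varepsilon).\tag{12}$$
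For $f=0$ the errors are $O(\varrho^{2/3})$. These estimates continue analytically across the real axis near $\hat u=\pm1$.

The *barrier* $W^f$ is the height function of the walks started on the top side from $\lfloor K(\mathsf H_\gamma+\varepsilon f)\rfloor$, with walkers only in $|\xi|\le\varrho^{-2/3}$. Let $\overline W^f$ be its deterministic approximation from Proposition 3.1. In both we add the constant that matches this initial height. Then $|W^f-\overline W^f|\le2\log^4N=o(\varepsilon K)$ on the box, w.o.p. Let $\mathcal Pf$ denote the Poisson extension of $f$ to $\mathbb H$.

**Lemma 4.1.** *(a) Fix $\eta>0$. Uniformly over the points of the box with $\operatorname{Im}\omega\ge\eta$ and with either $s\ge-1+\eta$ or $|\xi|=1$,*
$$\overline W^f=K\mathsf H_\gamma+\varepsilon K\big(\mathcal Pf(\hat u(s,\xi))+o(1)\big).$$

*(b) There is $r=r(\delta)>0$ such that for $|s|,|\xi|\le r$,*
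$$|\overline W^f-K\mathsf H_\gamma|\le\varepsilon K\big(C\|f\|_\infty\operatorname{Im}\omega+o(1)\big).$$

*Proof.* We use the following trapping argument. Suppose that $|z_{\bar t}|>R_1K$ on the semicircle $|\hat u|=R$, and that $z_{\bar t}$ maps some point inside it into $\{z\in\mathbb H:|z|<R_1K\}$. By continuity, $u_{\bar t}$ then maps the closed half-disc of radius $R_1K$ into $|\hat u|<R$.

*Step 1: $f=0$.* By (12), trapping applies with $R$ large, $R_1=0.7R$ and the point $iR/2$. Take $z=K(\xi+iC\varrho^{2/3})$ with $C$ large, and $u=u_{\bar t}(z)$. Then $\hat u$ is bounded and
$$\zeta':=\zeta_s(\omega_0)=\xi+O(\varrho^{2/3})$$
lies in $\mathbb H$. Hence $\omega_0=\omega_s(\zeta')$.

Since $\Phi_{-1}'=\log(-\omega_0)$, up to the additive constant just mentioned we have $\operatorname{Im}\Lambda_0(u)/K=\operatorname{Im}(\Phi_{-1}(\hat u)+b\hat u)+O(\varrho^{2/3})$. Substituting in (3) gives
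$$\operatorname{Im}\Lambda_{\bar t}(z)/K=\operatorname{Im}(\Phi_s(\zeta')+b\zeta')+O(\varrho^{2/3}\log(1/\varrho)).$$
We have $|\Lambda_{\bar t}'(z)|\le C\log(K/(\varrho\operatorname{Im}z))$ and $\Phi_s'=\log(-\omega_s)$. Moving $z$ and $\zeta'$ to the real axis therefore costs an error of the same order. So $\overline W^0=K\mathsf H_\gamma+o(\varepsilon K)$ on the whole box.

*Step 2: general $f$.* Apply (4) to the perturbations $\lambda f$, $0\le\lambda\le1$. This gives
$$\overline W^f-\overline W^0=\varepsilon K\int_0^1\mathcal Pf(\hat u_\lambda)\,d\lambda,\qquad\hat u_\lambda=u_{\bar t}(y)/K\text{ computed for }\lambda f.$$
At the points in (a), $\omega$ is a simple root of $\zeta_s(\omega)=\xi$. By (12) and Rouché's theorem, the equation $z_{\bar t}(u)=y$ has a root with $\hat u=\hat u(s,\xi)+o(1)$. For $\bar t>0$ this root has $\operatorname{Im}u=-\bar t\operatorname{Im}V>0$, so it is $u_{\bar t}(y)$. This proves (a).

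For (b), take $r$ and $\gamma_0$ much smaller than $\delta^3$. Trapping applies with $R=\delta/4$, $R_1=\delta^3/100$ and the point $i\delta/8$. Thus $|\hat u_\lambda|<\delta/4$. By (12), $\omega_{-1}(\hat u_\lambda)$ is within $o(1)$ of a root of the cubic, and so $\operatorname{Im}\hat u_\lambda\le2\operatorname{Im}\omega+o(1)$. Since $f=0$ on $|\xi|\le\delta/2$, we have $|\mathcal Pf(\hat u_\lambda)|\le C\|f\|_\infty\operatorname{Im}\hat u_\lambda$. ∎

Next consider $R_{\bar t,y}$ for a barrier, with $s\ge-\frac12$ and $|\xi|\le\delta/4$. All walkers start to the left of $y+\bar t$. So the zeros of $R_{\bar t,y}$ are the $a_i<y$, and its poles are the empty sites of $[y,y+\bar t)$. Initially the sites of $[-\delta K/2,0)$ are empty and those of $[0,\delta K/2-1]$ are occupied.

For $|\hat u|\le\delta/4$, replace the sums over zeros and poles by integrals. With an error $O(1/K)$, this gives $R'_{\bar t,0}/R_{\bar t,0}=\log q+G(u)+\log((u-\bar t)/u)$. Also
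$$R_{\bar t,y}(u)=R_{\bar t,0}(u)\,\frac{(-u)_y}{(\bar t-u)_y}.\tag{13}$$
Hence, if $y=0$ or if $\hat u$ stays a fixed distance from the segment between $0$ and $\xi$,
$$\frac{R'_{\bar t,y}}{R_{\bar t,y}}(u)=\log\frac{(s+1)\omega_0}{\hat u-\xi}+O(\varepsilon).\tag{14}$$

**Lemma 4.2.** *Let $\theta$ be small in terms of $\delta$. There is $\bar\varepsilon>0$ such that w.o.p. the following holds for all frames with $\varepsilon\le\bar\varepsilon$ and $|\gamma|\le\theta/10$. Suppose that the rectangle $-1\le s\le\theta^2$, $|\xi|\le1$ lies in $N\Pi$, that $H\le K\mathsf H_\gamma+\varepsilon K$ on it, and that $h=0$ for $s=-1$, $|\xi|\le\delta$. Then $h=0$ for $s\le-\theta^2/2$, $|\xi|\le\theta^3/50$.*

*Proof.* The lateral and bottom sides of the rectangle are liquid, and $\mathcal P\psi(\hat u)\ge c(\theta)$ on them. Take $C_*=2/c(\theta)$. By Lemma 4.1(a), the hypotheses give $H\le W^{f^+}$ on the whole boundary, w.o.p. The same inequality holds at vertices not interior to $\mathcal D_N$, where $H=H^0$. By monotonicity, it suffices to show that $W^{f^+}=H^0$ w.o.p. at the two points $s=-\theta^2/2$, $\xi=\pm\theta^3/50$.

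For the plus sign, let $\omega_0$ range over $[0.3\theta,0.5\theta]$. There
$$\omega_0^3+\gamma\omega_0^2+s\omega_0+\xi\le-0.07\,\theta^3,$$
which says that $\hat u-\xi\ge(s+1)\omega_0+0.07\,\theta^3$. The corresponding interval of $u$ has length of order $K$ and separates the zeros from the poles. By (14), $R'/R\le-c$ on it. So (10) bounds the expected number of dots by $Ce^{-cK}$. For the minus sign, use $[-0.5\theta,-0.3\theta]$. ∎

**Lemma 4.3.** *There is $\delta_1>0$ such that for each fixed $d\in(0,t_1]$, with probability tending to $1$, $h=0$ for $t\le-dN$, $|y|\le\delta_1d^{3/2}N$.*

*Proof.* Use Lemma 4.2 with $\delta=1/1000$ and a corresponding $\theta$. If $\delta_1$ is small, the claim holds for $d=t_1$ by (A).

Assume it for some $d$, and take a frame with
$$\gamma=0,\qquad T\approx\frac{dN}{1+2\theta^2},\qquad t_0\approx-2\theta^2T,\qquad K\approx1000\,\delta_1d^{3/2}N .$$
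If $\delta_1$ is small, independently of $d$, then $\varrho^{3/5}\le\bar\varepsilon/2$ and the rectangle of Lemma 4.2 lies in the wedge of (B). So $h=o(N)$ on it, and the lemma applies.

It gives $h=0$ down to $t=-d'N$, where $d'=2.5\,\theta^2T/N$, on the half-width $20\,\theta^3\delta_1d^{3/2}N\ge\delta_1d'^{3/2}N$. This proves the claim along a geometric sequence of values of $d$. The remaining values follow from the monotonicity of $h$, after decreasing $\delta_1$. ∎

## 5 Improvement of flatness

From now on, fix $\delta=\min(\delta_1\sqrt\kappa/2,\,1/100)$. We say that $H$ is *flat* in a frame if
$$|H-K\mathsf H_\gamma|\le\varepsilon K\ \text{ on the box},\qquad h=0\ \text{ for }s=-1,\ |\xi|\le\delta .$$
We only use frames whose box lies in $N\Pi$ and in the interior of $\mathcal D_N$.

On the lateral and bottom sides of the box, $\mathcal P\mathbb 1_{|\xi|\ge0.6}(\hat u)$ is bounded below. Fix $C_*$ so that $C_*$ times this lower bound is at least $2$. By Lemma 4.1(a), flatness then implies
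$$\overline W^{f^-}+\tfrac12\varepsilon K\le H\le\overline W^{f^+}-\tfrac12\varepsilon K\tag{15}$$
on these three sides. On the top side it implies $W^{f^-}\le H\le W^{f^+}$, because $h\ge0$.

Choose a sequence in $C_c^\infty(0.6,0.8)$ that is dense in the supremum norm. Let $\mathcal G_N$ be the event that the conclusion of Lemma 4.2 holds, and that the paths of Lemma 2.1 exist for $\varphi=\overline W^f$ and $E=2\log^4N$. The latter is required for every frame, for $f=f^\pm$, and for those of the first $N$ members of the sequence for which the barrier is defined. Then $\mathcal G_N$ holds w.o.p.

**Proposition 5.1.** *There are $\theta,\bar\varepsilon,C>0$, with $\theta^{-1/2}\in\mathbb N$, such that the following holds on $\mathcal G_N$ for large $N$. Suppose that $H$ is flat in a frame with $\varepsilon\le\bar\varepsilon$ and $|\gamma|\le\theta\gamma_0/2$. Then there are integers $M',J',t_0'$ with*
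$$|M'-M|\le C\varepsilon M,\qquad|J'-J|\le C\varepsilon M\varrho,\qquad|t_0'-t_0|\le C\varepsilon T,\tag{16}$$
*for which $H$ is flat with $T'=\lfloor\theta^2T\rfloor$ and $\varepsilon'=\theta^{1/2}\varepsilon$.*

*Proof.* The value of $\theta$ is chosen at the end, and the constants $C$ do not depend on it. If the statement fails, it fails along a sequence with $N\to\infty$, $\varepsilon\to0$ and $\gamma$ convergent. Put
$$g=\frac{H-K\mathsf H_\gamma}{\varepsilon K},\qquad|g|\le1 .$$

*Step 1: the boundary condition.* Every vertex is joined to the boundary of the box by the paths of Lemma 2.1. So (15) and the bound on the top side give $\overline W^{f^-}-o(\varepsilon K)\le H\le\overline W^{f^+}+o(\varepsilon K)$ throughout the box. By Lemma 4.1(b),
$$|g|\le C\operatorname{Im}\omega+o(1)\qquad\text{for }|s|,|\xi|\le r.\tag{17}$$

*Step 2: comparison with harmonic functions.* The map $(s,\xi)\mapsto\omega$ is a diffeomorphism from the liquid set onto $\mathbb H$. We regard $g$ as a function of $\omega$ on a half-disc $\mathbb D=\{\omega\in\mathbb H:|\omega|<r'\}$. Here $r'=r'(\delta)$ is so small that (17) applies on $\mathbb D$ and $\omega\mapsto\hat u$ is conformal there.

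Let $B\subset\mathbb D$ be a closed disc. The functions $\mathcal Pf(\hat u)$, $f\in C_c^\infty(0.6,0.8)$, approximate uniformly on $B$ every function harmonic near $B$. Indeed, suppose a measure on $\hat u(B)$ annihilates them. Its Green potential in $\mathbb H$ has zero Cauchy data on $(0.6,0.8)$, so it vanishes off $\hat u(B)$. The measure therefore annihilates all functions harmonic near $\hat u(B)$.

Together with Lemma 4.1(a) and the definition of $\mathcal G_N$, this gives:

**(P)** *For each fixed $F$ harmonic near $B$, every vertex $z\in B$ is joined to $\partial B$ by a lattice path on which $g-F\ge(g-F)(z)-o(1)$, and by one on which $g-F\le(g-F)(z)+o(1)$.*

Lattice paths that cross share a vertex. So (P) gives the maximum and minimum principles for $g-F$, up to $o(1)$, in every subregion of $B$ bounded by lattice paths, even a random one.

*Step 3: a Harnack inequality*, by a planar argument going back to Serrin [Se]. Use coordinates $z=x+ix'$ in which $B=\{|z|\le10\}$. Let $g_1$ be $\pm g$ times a bounded positive factor, plus a constant. Suppose that $g_1\ge0$ on $B$ and that $g_1(z_1)\ge1$ for some $|z_1|\le1$.

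By (P), there is a path from $z_1$ to $\partial B$ on which $g_1\ge1-o(1)$. After a rotation, it contains a left-right crossing of $[1,3]\times[-3,3]$. On the part of $[1,3]\times[-5,5]$ above this crossing, compare $g_1$ with
$$\cos\frac{\pi(x-2)}2\,\sinh\frac{\pi(5-x')}2\Big/\sinh4\pi .$$
Use the mirror image of this function below the crossing. We get $g_1\ge c$ on $\{2\}\times[-3,3]$. A second comparison, on $[-3,2]\times[-3,3]$ with a multiple of $\cos\frac{\pi x'}6\sinh\frac{\pi(x+3)}6$, gives $g_1\ge c$ on the unit disc.

Thus the oscillation of $g$ on a fixed disc is at most $1-c$ times its oscillation on the disc ten times larger, plus $o(1)$.

*Step 4: the new frame.* By Step 3, a subsequence of $g$ converges locally uniformly in $\mathbb D$ to a continuous function. By (P), the limit is harmonic. By (17), it vanishes on the real axis, and the convergence is uniform on $|\omega|\le r'/2$, frozen points included. The reflection principle gives
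$$g=\frac1\pi\operatorname{Im}\Big(g^{(1)}\omega+\frac{g^{(2)}\omega^2}2+\frac{g^{(3)}\omega^3}3\Big)+O(|\omega|^4)+o(1),$$
with real coefficients bounded by $C$. Up to rounding, put
$$t_0'=t_0-g^{(1)}\varepsilon T,\qquad J'=J+g^{(2)}\varepsilon M\varrho,\qquad M'=M(1+g^{(3)}\varepsilon).$$
By (11) and the continuity of $\omega$, the new profile absorbs the three displayed terms, up to $o(\varepsilon K)$.

On the new box we have $|\omega|\le C\theta$, and $K'\sim\theta^3K$. So $H$ differs from the new profile there by at most $(C\theta^4+o(1))\varepsilon K$. This is less than $\varepsilon'K'$ once $\theta$ is small. The condition $h=0$ on the new top segment follows from Lemma 4.2. This contradicts the assumed failure. ∎

## 6 The choice of a deterministic frame

We prove the first part of Theorem 1.3, in the following form.

**Proposition 6.1.** *There are deterministic frames with $M\sim\kappa N$, $t_0=o(N)$ and $\varepsilon=o(\gamma^2+K^{-2/3})$ in which $H$ is flat with probability tending to $1$.*

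*Proof.* By (B), Lemma 4.3 and a diagonal argument, $H$ is flat with probability tending to $1$ in an initial frame with
$$M=\lfloor\kappa N\rfloor,\qquad J=t_0=0,\qquad\varrho\ge1/\log N,\qquad\varrho^{1/2}\le\varepsilon\to0 .$$
Iterating Proposition 5.1 keeps $M\sim\kappa N$, $t_0=o(N)$, $|\gamma|\le\gamma_0$ and $\frac12\varrho^{1/2}\le\varepsilon\le\varrho^{1/2}N^{o(1)}$. The new data remain frames as long as $\varrho\ge N^{-0.28}$. However, $M,J,t_0$ depend on the tiling.

*Step 1: down to $T\approx N^{1/2}$.* By Fubini's theorem, we can fix one tiling $\widetilde H\in\mathcal G_N$, flat in the initial frame, such that the pair $(H,\widetilde H)$ satisfies Lemma 2.2(a) with probability tending to $1$. Iterate Proposition 5.1 for $\widetilde H$ until $|\gamma|>\theta\gamma_0/2$ or $T<N^{1/2}$. These frames are deterministic.

On each of their boxes $\widetilde h\le CK$, so $|H-\widetilde H|\le CK^{1/2}\log N$. Hence $H$ is also flat in all of them, once $\varepsilon$ is increased by $CK^{-1/2}\log N=o(1)$. The condition $h=0$ passes from each frame to the next by Lemma 4.2.

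If the iteration stopped because $|\gamma|>\theta\gamma_0/2$, we are done. Otherwise the last frame has $\varrho\asymp N^{-1/4}$ and $\varepsilon=N^{-1/8+o(1)}$. If $|J|>N^{0.7}$, then $\gamma^2\ge cN^{-0.1}\gg\varepsilon$, and again we are done.

*Step 2: down to $T\approx N^{5/11}$.* Suppose $|J|\le N^{0.7}$, and let $t_*$ be the value of $t_0$ in the last frame. Continue the iteration from this frame, now for the random $H$, until $T<N^{5/11}$. By (16), $J$ changes by at most $N^{5/8+o(1)}$. So $\gamma\to0$ throughout, and the iteration does not stop early. The final frame has
$$K\asymp N^{2/11},\qquad\varepsilon=N^{-3/22+o(1)},\qquad|t_0-t_*|\le N^{3/8+o(1)}=o(T).$$

Take two independent tilings. Their final boxes both contain the rectangle $|t-t_*|\le T/2$, $|y|\le K/2$. By Lemma 4.2, both have $h=0$ at $z_0=(t_*-\lfloor T/2\rfloor,0)$. On this rectangle, $H-\widetilde H$ is within $A=N^{1/22+o(1)}$ of the difference of two profiles (11).

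Along a column or a row, the derivative of that difference has the sign of $\operatorname{Im}w-\operatorname{Im}\widetilde w$ or of $\arg w-\arg\widetilde w$. These signs are semi-algebraic in all the variables. The number of intervals of monotonicity is therefore bounded by an absolute constant. Lemma 2.2(b) gives $|H-\widetilde H|\le A\log^3N$ on the rectangle.

Fix a typical $\widetilde H$ as before, take its parameters $M,J,t_0$, and replace $T$ by $\lfloor\theta^2T\rfloor$. With probability tending to $1$, $H$ is flat in this deterministic frame with $\varepsilon=N^{-3/22+o(1)}$; the condition $h=0$ again comes from Lemma 4.2. Here $\varepsilon K^{2/3}=N^{-1/66+o(1)}\to0$. ∎

## 7 Convergence to the cusp-Airy process

Take the frames of Proposition 6.1 and put $t_N=t_0$. By (15), Proposition 3.1 and monotonicity, there is a coupling in which, with probability tending to $1$,
$$W^{f^-}\le H\le W^{f^+}\quad\text{on the box}.\tag{18}$$
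Write $h^\pm=W^{f^\pm}-H^0$. These vanish on the top side near column $0$, so (9) computes their means. Every subsequence has a further subsequence along which $\gamma K^{1/3}$ converges in $[-\infty,\infty]$. The two cases below therefore complete the proofs of Theorems 1.3 and 1.1.

**Case 1: $\gamma K^{1/3}\to\beta\in\mathbb R$.** Then $\varepsilon K^{2/3}\to0$. For either barrier, fix $y$ and put
$$\bar t=T+\lfloor M^{1/3}\sigma\rfloor,\qquad u=K^{2/3}\tilde u .$$
Note that $M^{1/3}/T=K^{-2/3}$. Since $\hat u=\omega_0(1-\gamma\omega_0-\omega_0^2)$, formula (14) gives
$$K^{2/3}\,R'_{\bar t,0}(u)/R_{\bar t,0}(u)\to\sigma+\beta\tilde u+\tilde u^2$$
locally uniformly. By (13), for $\tilde u\neq0$,
$$M^{y/3}R_{\bar t,y}(u)/R_{\bar t,0}(0)\to(-\tilde u)^ye^{\Psi_\sigma(\tilde u)}.$$
Also $\bar t!\,R_{\bar t,0}(0)$ is proportional to $\bar t$, so the ratio of two such factors tends to $1$.

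In (8), deform the $u$-contour to $K^{2/3}(\Gamma_R+\mathcal C_2)$ and the $v$-contour to $K^{2/3}(\Gamma_L+\mathcal C_1)$. The circles take care of the finitely many poles near $0$. The function $R_{\bar t,0}$ has at least $cK$ zeros in $[-K,-K/2]$. So Lemma 3.3 bounds the integrand on the rays by a polynomial times a factor
$$\exp\big(C|\tilde u|-c\min(|\tilde u|^3,K^{2/3}|\tilde u|)\big)$$
in each variable. By dominated convergence, $M^{1/3}$ times the kernel (8), conjugated by $M^{y/3}$, converges to $\mathbb K_\beta$ locally boundedly and almost everywhere. The dots of both barriers thus converge vaguely to the determinantal process with kernel (1).

The same estimates apply to (9). Place the vertices $v_0<u_0$ of both pairs of rays to the right of $0$ if $y\ge0$, and to the left of $0$ if $y<0$. Then
$$\mathbb E\,h^\pm\to-\frac1{(2\pi i)^2}\iint\Big(\frac uv\Big)^y\frac{e^{\Psi_\sigma(u)-\Psi_\sigma(v)}}{(u-v)^2}\,du\,dv ,$$
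and the right side tends to $0$ as $\sigma\to-\infty$. No dots escape upwards, so the counts $h^\pm$ converge jointly to those of the limit process.

The two barriers have the same limit. By (18), $h$ has this limit too. On column $0$ the circles in (1) do not contribute, and the shift $u\mapsto u-\beta/2$, $v\mapsto v-\beta/2$ turns $\mathbb K_\beta$ into a conjugate of the Airy kernel in the variable $\beta^2/4-s$. This proves (i).

**Case 2: $\gamma K^{1/3}\to+\infty$.** Then $\varepsilon=o(\gamma^2)$ and $K\gamma^3\to\infty$. Put $s=\gamma^2\sigma$ and $u=\gamma Kx$. For $|x|,|\sigma|\le1$, formula (14) reads
$$R'_{\bar t,0}(u)/R_{\bar t,0}(u)=\gamma^2\big(\sigma+x+x^2+O(\gamma_0^2)+o(1)\big).$$
For $\sigma=1/5$ the bracket is at most $-0.03$ on $[-0.6,-0.4]$. By (10), $\mathbb E\,h^\pm\to0$ at this point of column $0$. Hence $\tau_0\ge t_0+\gamma^2T/5-1$ with probability tending to $1$.

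Now take $\sigma=1/10$, $y=1$ and the lower barrier. We have $R_{\bar t,1}(u)=-uR(u)$, where $R=R_{\bar t+1,0}$. Move both contours of (9) to rays from $v_0=-0.6\gamma K$ and $u_0=-0.15\gamma K$. The residues at $v=0$ and then at $u=0$ give
$$\mathbb E\,h^-=1-\frac1{2\pi i}\int\frac{R(u)}{R(0)}\frac{du}u-\frac1{(2\pi i)^2}\iint\frac{uR(u)}{vR(v)}\frac{du\,dv}{(u-v)^2}.$$
The polynomial $\frac1{10}+x+x^2$ is negative on $[-0.6,-0.15]$, and its integral from $0$ to $-0.15$ is negative. So $|R(u_0)/R(v_0)|$ and $|R(u_0)/R(0)|$ are both at most $e^{-cK\gamma^3}$. By Lemma 3.3, both integrals tend to $0$.

Since $h^-(t,1)\le h^-(t,0)+1$ and $\mathbb E\,h^-(t,0)\to0$, it follows that $h^-(t,1)\ge1$ with probability tending to $1$. By (18), with probability tending to $1$,
$$\tau_0-\tau_1\ge\gamma^2T/10-2=(\gamma K^{1/3})^2M^{1/3}/10-2 .$$
This is (ii) with the plus sign.

If $\gamma K^{1/3}\to-\infty$, use column $-1$, for which $R_{\bar t,-1}(u)=R_{\bar t-1,0}(u)/(-1-u)$. The same values of $x$ now give vertices to the right of the origin, and the roles of $u$ and $v$ are exchanged. This gives (ii) with the minus sign. ∎

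*Proof of Theorem 1.2.* Reflection in column $0$ is the map $(t,y)\mapsto(t+y,-y)$. For a symmetric domain, $h(t,y)$ and $h(t+y,-y)$ have the same law. Apply flatness at $(s,\xi)=(0,1)$ and at its mirror image $(\varrho,-1)$. This gives
$$\mathsf H_\gamma(0,1)+1-\mathsf H_\gamma(0,-1)=O(\varepsilon).$$
At $\gamma=0$ the two roots are $\omega=e^{i\pi/3}$ and $\omega=e^{2i\pi/3}$. The left side therefore vanishes at $\gamma=0$, and by (11) its derivative in $\gamma$ there is $\sqrt3/(2\pi)$. Hence
$$|\gamma|\le C\varepsilon=o(\gamma^2+K^{-2/3}),$$
which forces $\gamma K^{1/3}\to0$. Case 1 applies along the full sequence, with $\beta=0$. ∎
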